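# Chain-Based Neutralization Gives Every Function a Quadratic Randomized Encoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** A randomized encoding of a function is a polynomial map, in the input and in fresh randomness, whose output reveals the function value and hides everything else. Ishai and Kushilevitz showed in 2000 that degree three suffices for every function, and that degree two does not if privacy is perfect. The case of statistical privacy was left open. We show that degree two suffices, over every finite field. The privacy error is exponentially small, each output depends on three variables, and the size is polynomial for branching programs over a fixed field. Perfect correctness is possible for all functions exactly when the field has two or three elements. The scheme sends a payload through a chain of jamming masks, which cancel one another when a random seed is suitable and hide the payload when it is not. For the basic cubic function over $\mathbb F_2$, we show that privacy error $2^{-\kappa}$ costs $\Theta(\kappa)$ random bits. As a consequence of the scheme, any one-way function in $\mathrm{NC}^1$ yields a pseudorandom generator of degree two and locality three. Both values are optimal.

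## I. Introduction

A randomized encoding replaces a function $f(x)$ by a simpler function $E(x,r)$ whose distribution reveals $f(x)$ and nothing more. The degree of $E$ governs the interaction needed in secure computation, and its locality governs the parallel complexity of cryptography (cf. [1]–[5]). Every function has a perfect encoding of degree three [1], [2]. Most functions have no perfectly private encoding of degree two [1], so privacy appears to cost one extra degree. Whether this cost remains when a small statistical error is allowed was left open in [1] and, to our knowledge, has stayed open.

Degree two has been reached in other models. The multi-party encodings of [6] are quadratic after local preprocessing of higher degree. Those of [7] use correlated randomness of the form $(a,b,ab)$. Statistical additive encodings exist for all functions [8], but each party there applies an unrestricted local map. None of these is a quadratic map of the input and *uniform* randomness.

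The same gap appears in two other places. One-way functions of locality four follow from general assumptions, while locality three was obtained from specific ones, such as the hardness of decoding random linear codes [3] or of inverting random local functions [9]. Approximating the Shannon entropy of a polynomial map is known to be complete for the class $\mathrm{SZK}_L$ at degree three [10]. We close the gap in all three settings.

Our masking chain parallels the Markov chain-based interference neutralization of Li and Chen [11], designed for Gaussian wiretap networks. There, common randomness jams a signal at an eavesdropper. At the legitimate receiver each jamming term is cancelled by the next one, and the chain is extended until the residue is negligible.

In our scheme the two receivers correspond to two *events*. A random seed either satisfies the relation $c=ab$ or violates it. In the first event the masks of the chain cancel and a payload is delivered. In the second the payload would leak the input, so the jamming must survive. The new ingredient is a quadratic link that transmits when a hidden matrix is invertible, without revealing the matrix. One link leaks with constant probability, and the chain makes this residue exponentially small.

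Several components are classical. Telescoping masks appear in [12] and [3], multiplication triples are due to Beaver [13], and hiding a value behind a random multiple of a linear test is standard in conditional disclosure of secrets [14]. Amplifying a leaky encoding to get around an impossibility for perfect privacy is also the strategy of [8].

Section II gives the model and Section III states the results. Section IV presents an example. Sections V–VII contain the constructions, Section VIII the converses, and Section IX concludes. Throughout, $\mathbb F$ is a field with $q$ elements, $\Delta$ is total variation distance, $H$ is Shannon entropy, and logarithms are binary. Fresh variables are uniform and mutually independent.

## II. The Encoding Model

### A. Randomized encodings

An encoding of $f:\mathbb F^n\to\mathbb F^m$ is a polynomial map $E:\mathbb F^n\times\mathbb F^\rho\to\mathbb F^s$. We write $E(x)$ for $E(x,r)$ with uniform $r$.

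- The *degree* is the largest total degree of an output in $(x,r)$.
- The *locality* is the largest number of variables in an output.
- The *size* is the total number of variables, outputs and monomials.
- The *privacy error* is at most $\epsilon$ if a randomized simulator satisfies $\Delta(E(x),\mathrm{Sim}(f(x)))\le\epsilon$ for all $x$.

The decoder must output either $f(x)$ or a failure symbol, so it is never wrong. The encoding is *perfectly correct* if the decoder never fails.

A *branching program* is a directed acyclic graph whose edges carry affine functions of $x$. It computes the sum, over all source-to-sink paths, of the product of the labels. Every function $\mathbb F^n\to\mathbb F$ has such a program, and functions in $\mathrm{NC}^1$ have programs of polynomial size over $\mathbb F_2$. The basic cubic function is
$$\mu(x)=x_1x_2x_3+x_4 .$$

### B. Masking chains

A *chain of length $L$ for a vector $y$* is the sequence
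$$s_\ell=w_{\ell-1}-w_\ell,\qquad \ell=1,\dots,L,\qquad w_0=y,\quad w_L=0,\tag{1}$$
where $w_1,\dots,w_{L-1}$ are fresh. For fixed $y$, the shares $s_\ell$ are uniform subject to $\sum_\ell s_\ell=y$. In particular, any $L-1$ of them are jointly uniform, whatever $y$ is.

## III. The Main Results

### A. Removing the third degree

**Theorem 1 (Degree two).** *Let $f:\mathbb F^n\to\mathbb F^m$ be computed by branching programs of total size $S$. For every integer $\kappa\ge1$, $f$ has an encoding of degree two and locality three whose privacy error and failure probability are at most $2^{-\kappa}$. The encoding, decoder and simulator can be constructed and run in time $\mathrm{poly}(S,\kappa,q)$.*

*Proof:* See Sections V and VI-A. ∎

Thus every function over every finite field has a statistical encoding of degree two. By [1], the privacy error cannot be zero in general. The next result determines when decoding failures can be avoided.

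**Theorem 2 (Perfect correctness).** *If $q\in\{2,3\}$, the encoding of Theorem 1 can be made perfectly correct. If $q\ge4$, some function $\mathbb F\to\{0,1\}$ has no perfectly correct encoding of degree two with privacy error below $1/2$.*

*Proof:* See Sections V and VI-A for achievability and Section VIII-A for the converse. ∎

### B. How much randomness is required?

Let $\rho^*(\kappa)$ be the least number of random bits in a degree-two encoding of $\mu$ over $\mathbb F_2$ with privacy error at most $2^{-\kappa}$ and failure probability below one.

**Theorem 3 (Randomness).** *We have $\kappa-1\le\rho^*(\kappa)\le O(\kappa)$. The upper bound is attained with perfect correctness and $O(\kappa)$ outputs.*

*Proof:* See Section VI-B for achievability and Section VIII-B for the converse. ∎

### C. Consequences for cryptography and complexity

**Theorem 4 (Locality three).** *If there is a one-way function in $\mathrm{NC}^1$, then there is a pseudorandom generator of degree two over $\mathbb F_2$ and locality three. This generator is also a one-way function.*

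*Proof:* See Section VII-A. ∎

Under the same assumption, the earlier result was degree three and locality four [3], [15]. No further reduction is possible, since maps of degree one are inverted by linear algebra and maps of locality two by 2-SAT.

**Theorem 5 (Entropy).** *A polynomial-time algorithm converts any cubic map $p$ over $\mathbb F_2$ into a quadratic map $g$ and a number $\theta$ such that, on uniform inputs, $|H(g)-H(p)-\theta|\le1/100$.*

*Proof:* See Section VII-B. ∎

Approximating the entropy of cubic maps within an additive constant is complete for $\mathrm{SZK}_L$, the class of problems with statistical zero-knowledge proofs whose honest verifier and simulator run in logarithmic space [10]. By Theorem 5, the same holds for quadratic maps.

## IV. Scheme Example

Consider the function $\mu$. Given $a,b,c$ and fresh $u_1,u_2,u_3$, define the *payload* $y\in\mathbb F^6$ by
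$$\begin{aligned}
y_1&=x_1+a, & y_4&=y_2u_1+bx_3+u_2,\\
y_2&=x_2+b, & y_5&=ax_3+u_3,\\
y_3&=x_3+u_1,\quad & y_6&=y_1u_2+y_2u_3+cx_3+x_4 .
\end{aligned}\tag{2}$$
Each entry has degree at most two. Over any field, the terms in $u_1,u_2,u_3$ cancel in
$$\Phi(y)\triangleq y_1y_2y_3-y_1y_4-y_2y_5+y_6=\mu(x)+\underbrace{(c-ab)\,x_3}_{\text{interference}} .\tag{3}$$
If $(a,b)$ is uniform and hidden and $c=ab$, then $y$ is a perfect encoding of $\mu(x)$. But the substitution $c=ab$ makes $y_6$ cubic. We therefore draw $c$ uniformly, and arrange for $y$ to be received only if $c=ab$ happens to hold.

Take $\mathbb F=\mathbb F_2$. Then $c\ne ab$ exactly when one of the pairs
$$(a,\;c+1),\qquad (b,\;c+1),\qquad (a+c+1,\;b+c+1)\tag{4}$$
is zero. To a pair $g=(g_1,g_2)$ associate
$$A=\begin{pmatrix}g_1&g_2\\ g_2&g_1+g_2\end{pmatrix},\tag{5}$$
which has determinant one unless $g=0$. To send a value $s$, draw a fresh $\xi\in\mathbb F_2^2$ and fresh matrices $R_\lambda$. Publish $\mathrm{adj}(A)\xi$ and the four entries
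$$T(\lambda)=s+\underbrace{R_\lambda(\xi-A\lambda)}_{\text{jamming}},\qquad\lambda\in\mathbb F_2^2 .$$
All of these are quadratic.

If $g\ne0$, exactly one entry is free of jamming. Its position $\mathrm{adj}(A)\xi$ is uniform, so the receiver learns $s$ without learning which nonzero value $g$ takes. If $g=0$, all four entries are jammed unless $\xi=0$, an event of probability $1/4$.

Now send a chain (1) for $y$ over $3\tau$ such links, $\tau$ for each pair in (4). The first link carries $y$ jammed by $w_1$. The second neutralizes $w_1$ and introduces $w_2$, and so on. If $c=ab$, every link delivers its share and the masks cancel. If $c\ne ab$, some link is fully jammed except with probability at most $4^{-\tau}$, and then $y$ is hidden. Independent repetitions ensure that some trial has $c=ab$ with overwhelming probability.

## V. Achievability for the Basic Cubic Function

This section proves the following lemma.

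**Lemma 1.** *For every $q$ and $\kappa$, $\mu$ has a degree-two encoding $C$ of size $O(q^4\kappa(\kappa+\log q))$. Its failure probability is at most $2^{-\kappa}$, and is zero if $q\le3$. Moreover:*

1. *There is a variable $\Theta$, determined by the randomness alone, that is "regular" with probability at least $1-2^{-\kappa}$. Given any regular value of $\Theta$, the law of $C(x)$ depends only on $\mu(x)$.*
2. *There is a constant vector $e$ with $C(x,r)=C((x_1,x_2,x_3,0),r)+x_4e$.*

Write $N=C(0)$. The two properties imply
$$\Delta\big(C(x),\,N+\mu(x)e\big)\le2^{-\kappa},\tag{6}$$
so $w\mapsto N+we$ is a simulator.

### A. Seed generation

**Lemma 2.** *For every $q$ there are a uniform seed $z$ with $O(1)$ coordinates, linear forms $a,b,c$ in $z$, and $2\times2$ matrices $A_1,\dots,A_K$ with entries affine in $z$, where $K=O(q)$, with the following properties. Call $z$ good if all the $A_k(z)$ are invertible.*

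- *(S1) The seed is good with probability $\pi=\Omega(1/q)$. Given that it is good, $(a,b)$ is uniform and $c=ab$.*
- *(S2) Each $\det A_k$ is constant on the good seeds.*
- *(S3) If $q\le3$, each $A_k(z)$ is either invertible or zero.*

*Proof:* See Appendix A. ∎

### B. Signal design

Set
$$J=\lceil(\kappa+1)/\pi\rceil,\qquad \tau=\kappa+1+\lceil\log J\rceil,\qquad L=K\tau .$$

*1) A link.* For a matrix $A$ and a share $s\in\mathbb F^6$, draw fresh $\xi\in\mathbb F^2$ and fresh $R_\lambda\in\mathbb F^{6\times2}$ for $\lambda\in\mathbb F^2$. Output the *pointer* $\mathrm{adj}(A)\xi$ and the *table*
$$T(\lambda)=s+R_\lambda(\xi-A\lambda),\qquad\lambda\in\mathbb F^2 .\tag{7}$$

*2) A trial.* Draw a fresh seed $z$, form the payload (2), and take a chain $s_1,\dots,s_L$ for it. Output the *flags* $\det A_k(z)$ for $k\le K$. Send each share over its own link, using each matrix $A_k(z)$ for $\tau$ of the links.

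*3) The encoding.* Run $J$ independent trials on the same input $x$, with seeds $z_1,\dots,z_J$. If $q\le3$, add a *fallback block*. For this, take a fresh chain $h_1,\dots,h_J$ for $x$ and fresh $S_{jk}\in\mathbb F^{4\times4}$, and output
$$B_{jk}=h_j+S_{jk}\,\mathrm{vec}\,A_k(z_j),\qquad j\le J,\ k\le K,\tag{8}$$
where $\mathrm{vec}$ lists the four entries of a matrix.

In (7), $\lambda$ is a constant and $s$ has degree at most two. Hence all outputs have degree at most two. There are $O(JLq^2)$ outputs, each with $O(1)$ monomials, which gives the size bound. The variable $x_4$ is never multiplied by another variable, which gives property 2.

### C. Decoding

The flags show exactly which trials have good seeds. In a good trial, dividing a pointer by the corresponding flag gives $\lambda^*=A^{-1}\xi$, and $T(\lambda^*)=s$. The decoder sums the shares to get $y$ and outputs $\Phi(y)$. This equals $\mu(x)$ by (3) and (S1).

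All trials are bad with probability $(1-\pi)^J\le2^{-\kappa-1}$. In that case the decoder fails if $q\ge4$. If $q\le3$, it picks for each $j$ an index $k$ whose flag is zero. By (S3), $A_k(z_j)=0$, so $B_{jk}=h_j$. It then recovers $x=\sum_jh_j$ and outputs $\mu(x)$.

### D. Privacy analysis

Fix $A$, $\xi$ and $s$ in (7). An entry with $A\lambda=\xi$ equals $s$, and all other entries are uniform and independent. This has two consequences.

- (L1) If $A$ is invertible, then $\lambda^*=A^{-1}\xi$ is uniform. The link outputs $(\det A)\lambda^*$ and a table that equals $s$ at $\lambda^*$ and is uniform elsewhere. Its law depends only on $\det A$ and $s$.
- (L2) Call a link *closed* if $\xi$ is outside the image of $A$. The table of a closed link is uniform, whatever $s$ is. If $A$ is singular, the link is closed with probability at least $1-1/q$.

Let $\Theta$ consist of the set of good trials, together with the seed and all link vectors $\xi$ of every bad trial. Call $\Theta$ *regular* if some trial is good and every bad trial has a closed link. A bad trial uses a singular matrix on $\tau$ links, so
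$$\Pr[\Theta\text{ is irregular}]\le(1-\pi)^J+Jq^{-\tau}\le2^{-\kappa}.$$

Condition on a regular value of $\Theta$. The trials remain independent, and the seed of each good trial is uniform among the good seeds. We examine the three kinds of output.

*1) Good trials.* By (S2) the flags are constants. By (S2) and (L1), given the seed and $u_1,u_2,u_3$, the law of the trial's output depends only on $y$. The map
$$(a,b,u_1,u_2,u_3)\mapsto(y_1,\dots,y_5)$$
is triangular and hence bijective, so $(y_1,\dots,y_5)$ is uniform by (S1). The last entry $y_6$ is determined by $\Phi(y)=\mu(x)$. Thus the law of the trial depends only on $\mu(x)$.

*2) Bad trials.* The flags and pointers are determined by $\Theta$. Fix $u_1,u_2,u_3$, and hence $y$. The table of one closed link is uniform and independent of all shares. The other tables are generated from the other $L-1$ shares, which are jointly uniform whatever $y$ is. Thus the law of the trial depends only on $\Theta$.

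*3) The fallback block.* Condition further on all seeds. The block then uses only its own randomness. For a good trial $j$, every $A_k(z_j)$ is nonzero, so the $B_{jk}$ are uniform and independent of the shares. The remaining outputs involve at most $J-1$ of the shares $h_j$, and these are jointly uniform. The law of the block therefore depends only on $\Theta$, and not on $x$ or on the good seeds. In particular, given $\Theta$, the block is independent of the trials.

Together these prove property 1 and complete the proof of Lemma 1. If the fallback block is omitted, the same proof gives every claim except perfect correctness.

## VI. Achievability for General Functions

### A. Branching programs

We use the following known result.

**Lemma 3** ([2], [16])**.** *A function computed by branching programs of total size $S$ over $\mathbb F$ has a perfectly correct, perfectly private encoding of degree three. The encoding, decoder and simulator can be constructed and run in time $\mathrm{poly}(S,\log q)$.*

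We also use two splitting rules, as in [3]. Let an output be a sum of monomials $T_1+\dots+T_k$. With fresh $v_1,\dots,v_{k-1}$, fresh $w_i$, and $v_0=v_k=0$, replace it by one of
$$(T_i+v_{i-1}-v_i)_{i\le k},\tag{9}$$
$$(T_i-w_i,\;\;w_i+v_{i-1}-v_i)_{i\le k}.\tag{10}$$
In both cases the new vector is uniform subject to its sum being the old output. The number of outputs grows by exactly the number of fresh variables. Hence splitting preserves the privacy error and the failure probability. It also preserves the pseudorandomness and additive stretch of a generator.

Apply (9) to every output of the encoding in Lemma 3. We obtain a perfect encoding with $M=\mathrm{poly}(S)$ outputs, each of the form
$$g_i=\mu(\ell_{i1},\ell_{i2},\ell_{i3},\ell_{i4}),$$
where the $\ell_{ij}$ are affine in the input and the randomness. Replace each $g_i$ by an independent copy of $C(\ell_{i1},\dots,\ell_{i4})$, with parameter $\kappa+\lceil\log M\rceil$. Affine substitution keeps the degree at most two.

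The decoder recovers each $g_i$ and then $f(x)$. It fails with probability at most $2^{-\kappa}$, and never fails if $q\le3$.

Fix the randomness used by the $g_i$. By (6), the new output is within $2^{-\kappa}$ of $(N_i+g_ie)_{i\le M}$, where the $N_i$ are independent copies of $N$. The simulator samples $(g_i)$ from $f(x)$ and outputs this vector.

Finally, apply (10) to every output. The monomials have degree at most two, so the result has degree two and locality three. This proves Theorem 1 and the achievability part of Theorem 2.

### B. Linear randomness over the binary field

Lemma 1 uses $O(\kappa^2)$ random bits. To reach $O(\kappa)$, we combine constant-size copies of it with the algebraic-geometric secret sharing of Chen and Cramer [17].

Garcia and Stichtenoth [18] give a tower of function fields over $\mathbb F_{256}$, with steps of degree $16$, in which the number of rational places tends to infinity and its ratio to the genus tends to $15$. Each step multiplies the number of rational places by at most $16$. So there is a member with distinct rational places $P_\infty,P_0,P_1,\dots,P_\nu$ and genus $\gamma$, where $\kappa\le\nu=O(\kappa)$ and $\gamma\le\nu/12$.

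Put $t=\lfloor\nu/10\rfloor$ and $D=(2\gamma+t)P_\infty$, and let $\mathcal L(D)$ be the Riemann–Roch space. We need two facts.

- By the Riemann–Roch theorem, evaluation of $\mathcal L(D)$ at any $t+1$ of $P_0,\dots,P_\nu$ is surjective.
- Since $\deg 3D\le0.8\nu$, an element of $\mathcal L(3D)$ is determined by its values at $P_1,\dots,P_\nu$.

Choose $\phi_1,\phi_2,\phi_3\in\mathcal L(D)$ and $\phi_4\in\mathcal L(3D)$ independently and uniformly subject to $\phi_i(P_0)=x_i$. Their values are $\mathbb F_2$-affine in $x$ and in $O(\nu)$ random bits. The function
$$\psi=\phi_1\phi_2\phi_3+\phi_4$$
is uniform in $\mathcal L(3D)$ subject to $\psi(P_0)=\mu(x)$, and is independent of $(\phi_1,\phi_2,\phi_3)$.

For each $j\ge1$, the value $\psi(P_j)$ is a fixed cubic map $\mathbb F_2^{32}\to\mathbb F_2^8$ of the four values $\phi_i(P_j)$. Encode it by (9) and Lemma 1. Choose a constant parameter so that all copies of $C$ at this place are regular with probability at least $1-2^{-20}$, and call the place regular in that event. The whole encoding is quadratic and perfectly correct, with $O(\nu)$ random bits and outputs.

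Condition on all the variables $\Theta$, and suppose that at most $t$ places are irregular. Given the $\phi_i$, the law of the output depends only on $\psi$ and on the values of $\phi_1,\phi_2,\phi_3$ at the irregular places. By the first fact, these values are uniform for every $x$, and they are independent of $\psi$. So the conditional law of the output depends only on $\mu(x)$.

More than $t$ places are irregular with probability at most
$$2^\nu\,2^{-20(t+1)}\le2^{-\nu}\le2^{-\kappa}.$$
The simulator that encodes $(0,0,0,\mu(x))$ therefore has error at most $2^{-\kappa}$. This proves the upper bound in Theorem 3.

## VII. Achievability for Generators and Entropy

In this section $q=2$ and the fallback block is omitted. Let $C$ have $\rho$ random bits and $s$ outputs, both $O(\kappa^2)$, and put $h=H(N)$.

**Lemma 4.** *The number $h$ can be computed within $2^{-\kappa}$ in time $\mathrm{poly}(\kappa)$.*

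*Proof:* See Appendix B. ∎

Two laws on $\{0,1\}^s$ at distance at most $\epsilon\le1/2$ have entropies within $\epsilon s+h_2(\epsilon)$, where $h_2$ is the binary entropy function. Also, a bit $w$ is decoded from $N+we$ except with probability $2^{-\kappa}$. Hence, for some $\eta=2^{-\kappa}\mathrm{poly}(\kappa)$ and a uniform bit $U$,
$$|H(C(x))-h|\le\eta\ \text{ for all }x,\qquad H(N+Ue)\ge h+1-\eta .\tag{11}$$

### A. Proof of Theorem 4

A one-way function in $\mathrm{NC}^1$ gives a pseudorandom generator in $\mathrm{NC}^1$ [15], and hence one of degree three [3]. After truncating and applying (9), we have a generator $G:\{0,1\}^n\to\{0,1\}^m$ with $m=n+1$, each of whose outputs is $\mu$ of affine forms.

Encoding $G$ destroys uniformity of the output. We restore it by hashing, following [19]. We use the leftover hash lemma: if $Z$ has min-entropy at least $k+d$ and $S$ is a uniform binary matrix with $k$ rows, then $(S,SZ)$ is within $2^{-d/2}$ of uniform.

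*1) Encoding.* Set
$$\kappa=n,\qquad t=64(\rho+1)^2mn,\qquad M=tm,\qquad d=(\rho+1)\sqrt{Mn}=t/8 .$$
Run $G$ on $t$ independent seeds, jointly denoted $X$. Encode its $M$ output bits by independent copies of $C$. Let $R\in\{0,1\}^{M\rho}$ be their randomness and $Y\in\{0,1\}^{Ms}$ their output.

By (6) and the pseudorandomness of $G$, the vector $Y$ is computationally indistinguishable from $Y^*=(N_i+U_ie)_{i\le M}$, where the $U_i$ are fresh bits.

*2) Min-entropy.* Given $X$ and $Y$, the vector $R$ is uniform on a set of size $2^{M\rho}\Pr[Y\mid X]$. For fixed $X$, the quantity $-\log\Pr[Y\mid X]$ is a sum of $M$ independent terms in $[0,\rho]$. By (11) and Hoeffding's inequality, except with probability $\exp(-2n)$, the conditional min-entropy of $R$ is at least
$$M(\rho-h-\eta)-d .$$
Similarly, $-\log\Pr[Y^*]$ is a sum of $M$ independent terms in $[0,\rho+1]$. So $Y^*$ is within $\exp(-2n)$ of a source with min-entropy at least
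$$M(h+1-\eta)-d-1 .$$

Use Lemma 4 to compute $\hat h$ with $|\hat h-h|\le1/M$, and put
$$k_1=\lfloor M(\hat h+1)-3d\rfloor,\qquad k_2=\max\{0,\lfloor M(\rho-\hat h)-3d\rfloor\}.$$
For large $n$, the min-entropy bound for $Y^*$ exceeds $k_1$ by at least $d\ge n$. The same holds for $R$ and $k_2$, unless $k_2=0$, in which case nothing is extracted from $R$.

*3) The generator.* Take fresh matrices $S_1$ and $S_2$ with $k_1$ and $k_2$ rows, and a fresh $V\in\{0,1\}^{Ms}$. Define the quadratic map
$$G'(X,R,S_1,S_2,V)=(S_1,\;S_2,\;S_2R,\;Y+V,\;S_1V).$$
The vector $Z=Y+V$ is uniform and independent of $(X,R,S_1,S_2)$, and $S_1V=S_1Z+S_1Y$. It therefore suffices to show that $(S_1,S_2,S_2R,S_1Y)$ is pseudorandom.

By the leftover hash lemma, $(S_2,S_2R)$ may be replaced by uniform bits independent of $(S_1,Y)$. Then $Y$ may be replaced by $Y^*$. Finally, $(S_1,S_1Y^*)$ is close to uniform by the same lemma.

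The stretch of $G'$ is
$$k_1+k_2-tn-M\rho\ \ge\ t-6d-2=t/4-2\ \ge\ n .$$
Applying (10) gives locality three, with the same degree and stretch. Intermediate input lengths are handled by copying unused input bits to the output.

A uniform string lies in the image with probability at most $2^{-n}$. An efficient inverter would thus be a distinguisher, so the generator is one-way. ∎

### B. Proof of Theorem 5

Apply (9) to $p$, using $k$ fresh bits in total. The new output $W$ has some length $M$ and entropy $H(p)+k$. Let $g$ be the quadratic map obtained by encoding each bit of $W$ with $C$.

By (6), the output of $g$ is within $M2^{-\kappa}$ of $\tilde Y=(N_i+W_ie)_{i\le M}$. Moreover,
$$H(\tilde Y)=H(W)+Mh-H(W\mid\tilde Y),\qquad 0\le H(W\mid\tilde Y)\le M2^{-\kappa}.$$
By continuity of entropy,
$$|H(g)-H(p)-k-Mh|\le2^{-\kappa}\,\mathrm{poly}(M,\kappa).$$
Take $\kappa$ to be a sufficiently large constant multiple of $M$, and put $\theta=k+M\hat h$, with $\hat h$ from Lemma 4. ∎

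## VIII. Converse

### A. Perfect correctness fails for $q\ge4$

Since $q\ge4$, there is $\omega\in\mathbb F\setminus\{0,1\}$ with $2\omega\ne1$. Let $f(x)=1$ if $x=\omega$, and $f(x)=0$ otherwise.

Suppose $E$ is a degree-two encoding of $f$ with privacy error below $1/2$. Since $f(0)=f(1)$, we have $\Delta(E(0),E(1))<1$. Hence $E(0,r_0)=E(1,r_1)$ for some $r_0,r_1$. Restrict $E$ to the line through these two points:
$$g(t)=E\big(t,\;r_0+t(r_1-r_0)\big)=\alpha+\beta t+\gamma t^2 .$$
From $g(0)=g(1)$ we get $\beta=-\gamma$, and therefore $g(t)=g(1-t)$ for all $t$.

So the inputs $\omega$ and $1-\omega$ have a common possible output. But $1-\omega\ne\omega$, so $f(\omega)=1$ and $f(1-\omega)=0$. No decoder is correct on both, which completes the proof of Theorem 2.

### B. The randomness bound

Suppose a degree-two encoding $E$ of $\mu$ over $\mathbb F_2$ has privacy error at most $2^{-\kappa}$ and uses $\rho<\kappa-1$ random bits. If $\mu(x)=\mu(x')$, then
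$$\Delta(E(x),E(x'))\le2^{1-\kappa}<2^{-\rho}.$$
This distance is an integer multiple of $2^{-\rho}$, so it is zero. Privacy is thus perfect. We finish with a Fourier argument in the manner of [1].

Let $g(x,r)$ be any sum of outputs of $E$. By Dickson's theorem [20, Ch. 15], an invertible linear change of $r$ gives
$$g(x,r)=\sum_{i=1}^kr_{2i-1}r_{2i}+\sum_{j=1}^\rho\ell_j(x)r_j+g(x,0),$$
where the $\ell_j$ are affine. Consequently
$$\mathbb E_r(-1)^{g(x,r)}=2^{-k}\,(-1)^{g(x,0)+\sum_i\ell_{2i-1}(x)\ell_{2i}(x)}\;\mathbf 1\big[\ell_j(x)=0\text{ for all }j>2k\big].$$

The left side depends only on $\mu(x)$. Neither level set of $\mu$ is an affine subspace, so the indicator is constant. If it equals one, the exponent is a quadratic function that depends only on $\mu(x)$. Since $\mu$ has degree three, the exponent is constant too.

Every Fourier coefficient of the law of $E(x)$ is therefore independent of $x$, and so is the law itself. A decoder that is never wrong must then always fail. This proves $\rho^*(\kappa)\ge\kappa-1$ and completes the proof of Theorem 3.

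## IX. Conclusion

The third degree in randomized encodings is needed only for perfect privacy. With an exponentially small privacy error, a chain of mutually cancelling masks gives degree two and locality three over every finite field. Over the two smallest fields, and over no others, perfect correctness can always be kept.

Two quantitative questions remain. Our size is polynomial in $q$, and we do not know whether polynomial dependence on $\log q$ is possible. Our generator has sublinear stretch, and we do not know whether linear stretch at locality three follows from a general assumption.

## Appendix A: Proof of Lemma 2

*Case $q=2$.* Take $z=(a,b,c)$ and the three matrices (5) attached to the pairs (4). The pairs vanish, respectively, on
$$\{001,011\},\qquad\{001,101\},\qquad\{001,110\}.$$
The union of these sets is $\{c\ne ab\}$, so (S1) holds with $\pi=1/2$. The determinant of (5) is $g_1^2+g_1g_2+g_2^2$, which is one for $g\ne0$, and the matrix is zero for $g=0$. This gives (S2) and (S3).

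*Case $q=3$.* Take $z\in\mathbb F_3^9$, indexed by $i=(i_1,i_2)\in\mathbb F_3^2$. Use the $46$ matrices $\ell(z)I$, where $\ell$ ranges over
$$z_i-2,\qquad z_i+z_j-2\ \ (\text{unordered pairs }i\ne j),\qquad \sum_iz_i .$$
These forms are all nonzero exactly when each $z_i$ is $0$ or $1$, at most one $z_i$ is $1$, and some $z_i$ is $1$. So the good seeds are the nine unit vectors, and $\pi=3^{-7}$. The forms
$$a=\sum_ii_1z_i,\qquad b=\sum_ii_2z_i,\qquad c=\sum_ii_1i_2z_i$$
satisfy (S1). Each determinant is $\ell(z)^2$, which equals one whenever $\ell(z)\ne0$. This gives (S2), and (S3) is immediate.

*Case $q\ge4$.* Take $z=(a,b,c)$ and, for each $\delta\in\mathbb F\setminus\{0\}$,
$$A_\delta=\begin{pmatrix}a&c-\delta\\1&b\end{pmatrix},\qquad\det A_\delta=ab-c+\delta .$$
All $q-1$ determinants are nonzero exactly when $c=ab$, and then $\det A_\delta=\delta$. Hence (S1) and (S2) hold with $\pi=1/q$. ∎

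## Appendix B: Proof of Lemma 4

On the fixed input $0$, the $J$ trials are independent and identically distributed. It suffices to compute the entropy of one trial.

A trial outputs three flags and $L=3\tau$ link outputs from an alphabet of constant size. The shares are exchangeable, so the law is invariant under permutations of links that use the same matrix. The probability of an output string therefore depends only on the flags and on three histograms. There are $\mathrm{poly}(\tau)$ such classes, and their sizes are products of multinomial coefficients.

To compute the probability of one string, sum over the constantly many values of $(z,u_1,u_2,u_3)$. For each value, sum over $w_1,\dots,w_{L-1}$ by multiplying $L$ transfer matrices of order $2^6$. All probabilities are rationals of polynomial length, so the entropy can be evaluated to the required precision in polynomial time. ∎
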